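\documentclass[11pt]{article}
\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage[margin=1in]{geometry}
\newcommand\bbox{\hfill\quad\rule{4pt}{8pt}\bigbreak}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\claim}[2]{\bigskip\noindent(#1) {\em #2}\bigskip\par\noindent}

\title{Separating cliques from stable sets in graphs with no 5-hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yannakakis showed that every $n$-vertex graph has a family of $n^{O(\log n)}$ cuts such that each clique is separated
from each disjoint stable set by one of the cuts. For general graphs this bound is best possible. We prove that
$O(n^{21})$ cuts suffice for every graph with no induced cycle of length five. Consequently, polynomially many cuts
suffice for graphs with no odd hole, and for perfect graphs; the last statement answers a question of Yannakakis from 1991.
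These classes do not have pure pairs of linear size, and the proof does not use pure pairs.
\end{abstract}

\section{Introduction}

Graphs are finite and simple throughout. We write $|G|$ for the number of vertices of $G$, $\overline{G}$ for its
complement, $N(v)$ for the set of neighbours of a vertex $v$, and $N[v]$ for $N(v)\cup\{v\}$. A graph is {\em $H$-free}
if it has no induced subgraph isomorphic to $H$. A {\em hole} is an induced cycle of length at least four, and $C_5$ is
the cycle of length five. A vertex is {\em complete} to a set if it is adjacent to all members of the set. Two disjoint
sets of vertices form a {\em pure pair} if all possible edges between them are present, or none are.

A hereditary class has the {\em strong Erd\H{o}s-Hajnal property} if, for some $\varepsilon>0$, each of its members $G$
with $|G|>1$ has a pure pair of sets of size at least $\varepsilon|G|$. Chudnovsky, Scott, Seymour and
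Spirkl~\cite{pure1} proved the following.

\begin{thm}\label{forests}
If $H$ is a forest, then the class of graphs that are $H$-free and $\overline{H}$-free has the strong
Erd\H{o}s-Hajnal property.
\end{thm}

Linear pure pairs have two well-known uses. They give cliques or stable sets of polynomial size, as the
Erd\H{o}s-Hajnal conjecture asks; and they allow cliques to be separated from stable sets with few cuts. This paper is
about the second.

A set $X\subseteq V(G)$ {\em separates} a clique $K$ from a stable set $S$ if $K\subseteq X$ and $S\cap X=\emptyset$.
A {\em CS-separator} of $G$ is a family of subsets of $V(G)$ such that every clique is separated from every stable set
disjoint from it by some member of the family. A class has the {\em clique-stable set separation property} if its
members $G$ have CS-separators of size at most polynomial in $|G|$.

This notion comes from the work of Yannakakis~\cite{yannakakis} on linear programs for the stable set polytope. He
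showed that every $n$-vertex graph has a CS-separator of size $n^{O(\log n)}$, and asked whether a polynomial bound
holds. G\"o\"os~\cite{goos} showed that for general graphs it does not. The lower bound was improved by Balodis,
Ben-David, G\"o\"os, Jain and Kothari~\cite{balodis}, and then to the optimal $n^{\Omega(\log n)}$ by
Pabbaraju~\cite{pabbaraju}. That leaves the case which motivated the problem (see~\cite{BLMP,LT}):

\begin{thm}\label{question}
{\bf Question: }Does the class of perfect graphs have the clique-stable set separation property?
\end{thm}

More generally, one would like to know for which graphs $H$ the $H$-free graphs have the property. Bousquet, Lagoutte
and Thomass\'e~\cite{BLT} showed that it follows from the strong Erd\H{o}s-Hajnal property, and so it holds for the
classes in \ref{forests}. They also proved it for $H$-free graphs when $H$ is a split graph or the five-vertex path.
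It is known for comparability graphs and chordal graphs~\cite{yannakakis}, for perfect graphs with no balanced skew
partition (Lagoutte and Trunck~\cite{LT}), for apple-free and for cap-free graphs (Bousquet, Lagoutte, Maffray and
Pastor~\cite{BLMP}), and for a family of classes each defined by two excluded subgraphs (Chudnovsky and
Seymour~\cite{claws}).

Linear pure pairs cannot settle \ref{question}, because Fox~\cite{fox} showed that even comparability graphs need not
have them. Nor can they handle the exclusion of a cycle, as sparse random graphs of large girth show. Nevertheless, we
prove that excluding $C_5$ is enough:

\begin{thm}\label{main}
There is a constant $c$ such that every non-null $C_5$-free graph $G$ has a CS-separator of size at most $c|G|^{21}$.
\end{thm}

This is the counterpart for separation of the theorem of~\cite{fivehole}, that $C_5$-free graphs satisfy the
Erd\H{o}s-Hajnal conjecture, although the two proofs are unrelated. Since $C_5$ is an odd hole, and is not perfect, we
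deduce that the answer to \ref{question} is yes:

\begin{thm}\label{perfect}
The class of graphs with no odd hole, and hence the class of perfect graphs, has the clique-stable set separation
property.
\end{thm}

The proof of \ref{main} is elementary, and uses no structure theory for perfect graphs. It is completed in section
\ref{sec:signatures}.

Some of its ingredients have precedents. Cuts defined by having a neighbour in a set that is specified by a few vertices
appear in~\cite{claws}. Comparing an unknown partition of the vertex set with a fixed one of the same kind is how Feder,
Hell, Klein and Motwani~\cite{FHKM} count ``sparse-dense'' partitions. The ``signatures'' of section
\ref{sec:signatures} were suggested by the fact that graphs with no hole of length four have few maximal
cliques (Farber~\cite{farber}).

\section{Small sets, and a sketch of the proof}

Let $G$ be a graph. For $p,q,r\in V(G)$, not necessarily distinct, let $F(p,q,r)$ be the set of all vertices that have a
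neighbour in
$$N(p)\setminus (N[q]\cup N[r]).$$
Let $\overline{F}(p,q,r)$ be the set defined in the same way in $\overline{G}$. For $P\subseteq V(G)$, the
{\em $P$-sets} are the sets
$$\{p\},\quad N(p),\quad F(p,q,r),\quad \overline{F}(p,q,r)\qquad (p,q,r\in P).$$
Call two vertices equivalent if they belong to exactly the same $P$-sets. The equivalence classes are the
{\em $P$-cells}. The following are clear:
\begin{itemize}
\item every $P$-set is a union of $P$-cells;
\item if $P\subseteq P'$, then every $P'$-cell is included in a $P$-cell;
\item $G$ and $\overline{G}$ have the same $P$-cells; and
\item the number of $P$-cells is bounded by a function of $|P|$.
\end{itemize}

A {\em CS-pair} is a pair $(K,S)$ where $K$ is a clique, $S$ is a stable set, and $K\cap S=\emptyset$. Fix such a pair,
and call a $P$-cell {\em mixed} if it meets both $K$ and $S$. If no $P$-cell is mixed, then the union of the $P$-cells
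that meet $K$ separates $K$ from $S$. We say $(K,S)$ is {\em hard} if there is a mixed $P$-cell for every
$P\subseteq V(G)$ with $|P|\le 21$. Thus $O(|G|^{21})$ sets suffice to separate all the CS-pairs that are not hard.

A set $X\subseteq V(G)$ is {\em $r$-small}, with respect to $(K,S)$, if for some $P$ with $|P|\le r$, no mixed $P$-cell
meets $X$. Subsets of $r$-small sets are $r$-small, and $r$-small sets are $(r+1)$-small. We shall use the next
observation constantly, and without further reference.

\begin{thm}\label{small}
The union of an $r$-small set and an $r'$-small set is $(r+r')$-small. If $(K,S)$ is hard, then neither $K$ nor $S$ is
$21$-small.
\end{thm}
\Proof
Every mixed $(P\cup P')$-cell is included in a mixed $P$-cell and in a mixed $P'$-cell, which gives the first assertion.
The second holds because a mixed cell meets both $K$ and $S$.~\bbox

Hard pairs cannot be expected to disappear. For instance, let $V(G)$ be the union of a clique $K$ and a stable set $S$,
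with random edges between them. Then boundedly many neighbourhoods will not distinguish $K$ from $S$. But this causes no
difficulty, since $G$ has essentially only one such partition, and we can simply add it to our family. The plan is to
show that something similar happens in every $C_5$-free graph. There are three steps.

First, let $(K,S)$ be hard. We show that for every vertex, either its neighbourhood or the complement of its
neighbourhood is small. Let $Z$ and $A$ be the sets of vertices of the first and second kind respectively. Then
$K\subseteq A$ and $S\subseteq Z$, so $A$ separates the pair. However, $A$ depends on $(K,S)$, and it remains to show
that polynomially many of these sets will do.

Second, we show that for every $u\in Z$ there are $a,a'\in K$, nonadjacent to $u$, such that every common neighbour of
$u,a,a'$ belongs to $A$. The point is that if $(K_0,S_0)$ is {\em another} pair, and $K_0$ happens to contain $a,a'$, then
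all neighbours of $u$ in $K_0$ belong to $A$. This is the longest step.

Third, we choose two vertices of $Z$ that together have as many neighbours in $K$ as possible. We record them, the
vertices supplied for them by the second step, and one vertex of $K$ adjacent to neither. We do the same in the
complement. Suppose that $(K_0,S_0)$ is a hard pair with the same record, and with partition $(A_0,Z_0)$. Then it turns
out that $K\cap Z_0$ and $S\cap Z_0$ are easy to separate, since otherwise we could improve the choice made for
$(K_0,S_0)$. The same holds within $A_0$. So one partition for each record is enough.

\section{The partition given by a hard pair}

We begin with a standard property of $C_5$-free graphs.

\begin{thm}\label{nested}
Let $G$ be $C_5$-free, let $u\in V(G)$, let $T\subseteq N(u)$ be stable, and let $Q\subseteq V(G)\setminus N[u]$ be a
clique. Then the sets $N(t)\cap Q\;(t\in T)$ are linearly ordered by inclusion, and so are the sets
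$N(q)\cap T\;(q\in Q)$. In particular, if $Q\ne\emptyset$ and every vertex of $Q$ has a neighbour in $T$, then some
vertex of $T$ is complete to $Q$.
\end{thm}
\Proof
If either family is not linearly ordered, then there exist $t,t'\in T$ and $q,q'\in Q$ such that $tq,t'q'$ are edges and
$tq',t'q$ are not. But then $u,t,q,q',t'$ are the vertices in order of a hole of length five. For the last assertion,
take $t\in T$ with $N(t)\cap Q$ maximal.~\bbox

\begin{thm}\label{partition}
Let $(K,S)$ be a hard CS-pair in a $C_5$-free graph $G$. There is a unique partition $(A,Z)$ of $V(G)$ with the following
property. For each $v\in V(G)$ there is a set $P(v)$, with $v\in P(v)$ and $|P(v)|\le 2$, such that
\begin{itemize}
\item if $v\in A$, then every mixed $P(v)$-cell is included in $N(v)$; and
\item if $v\in Z$, then every mixed $P(v)$-cell is disjoint from $N[v]$.
\end{itemize}
Moreover, $K\subseteq A$ and $S\subseteq Z$, and we may take $P(v)=\{v\}$ when $v\in K\cup S$.
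\end{thm}
\Proof
No vertex $v$ admits both conclusions, even with different choices of $P(v)$, for then $V(G)$ would be $4$-small. So it
suffices to show that each vertex admits one of them. Note that if $v\in P$, then the $P$-cell $\{v\}$ is not mixed, and
so every mixed $P$-cell is either included in $N(v)$ or disjoint from $N[v]$.

Suppose that $v\in P\cap K$. Then every mixed $P$-cell contains a vertex of $K\setminus\{v\}$, and hence is included in
$N(v)$. Similarly, if $v\in P\cap S$, then every mixed $P$-cell is disjoint from $N[v]$. This deals with the vertices in
$K\cup S$.

Now let $v\notin K\cup S$, and put $T=S\cap N(v)$ and $Q=K\setminus N(v)$. If $Q=\emptyset$, then every mixed
$\{v\}$-cell is included in $N(v)$. So we assume that $Q\ne\emptyset$. By \ref{nested}, either some $k\in Q$ has no
neighbour in $T$, or some $s\in T$ is complete to $Q$.

In the first case, let $C$ be a mixed $\{v,k\}$-cell. Then $C\subseteq N(k)$, and so $C\cap T=\emptyset$. Since $C$ meets
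$S$, it follows that $C$ is disjoint from $N[v]$.

In the second case, let $C$ be a mixed $\{v,s\}$-cell. Then $C\cap N(s)=\emptyset$, and so $C\cap Q=\emptyset$. Since $C$
meets $K$, it follows that $C\subseteq N(v)$. This proves \ref{partition}.~\bbox

We call $(A,Z)$ the {\em partition of} $(K,S)$. Thus $V(G)\setminus N(v)$ is $2$-small when $v\in A$, and $1$-small when
$v\in K$; and $N[v]$ is $2$-small when $v\in Z$, and $1$-small when $v\in S$.

All of this is invariant under taking complements. Indeed, $\overline{G}$ is $C_5$-free, because $C_5$ is
self-complementary; $(S,K)$ is a CS-pair of $\overline{G}$ with the same mixed cells, and so is hard; and its partition is
$(Z,A)$.

\section{Avoiding common neighbours}

In this section we carry out the second step of the sketch.

\begin{thm}\label{avoid}
Let $(K,S)$ be a hard CS-pair in a $C_5$-free graph $G$, with partition $(A,Z)$, and let $u\in Z$. Then there exist
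$a,a'\in K\setminus N[u]$, possibly equal, such that no vertex in $Z\cap N(u)$ is adjacent to both $a,a'$.
\end{thm}
\Proof
Let $K'=K\setminus N[u]$. Since $N[u]$ is $2$-small, $K'$ is not $19$-small. Suppose the result is false, and choose
$Y\subseteq Z\cap N(u)$ minimal such that every two vertices of $K'$, equal or not, have a common neighbour in $Y$.

If $y,y'\in Y$ were distinct and nonadjacent, then by \ref{nested} one of $N(y)\cap K'$, $N(y')\cap K'$ would include the
other, contrary to the minimality of $Y$. So $Y$ is a clique. For $X\subseteq Y$, let $D(X)$ be the set of vertices in
$K'$ that have a neighbour in $X$. Thus $D(Y)=K'$.

\claim{1}{Let $X\subseteq Y$, and suppose that $D(X)$ is not $r$-small. Let $B$ be the set of all $k\in K'$ such that
$D(X\setminus N(k))$ is $r$-small. Then $B$ is $(r+2)$-small.}
We may assume that $B\neq\emptyset$. Choose $k\in B$ with $N(k)\cap X$ minimal under inclusion. Since $D(X)$ is not
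$r$-small, there exists $y\in N(k)\cap X$. Let $k'\in B\setminus N(y)$. By the choice of $k$, the set $N(k')\cap X$ is not
included in $N(k)\cap X$, and so $k'\in D(X\setminus N(k))$. Hence
$$B\subseteq N(y)\cup D(X\setminus N(k)).$$
Since $y\in Z$, the set $N(y)$ is $2$-small. This proves (1).

\bigskip

For $k\in K'$, let $S_k$ be the set of vertices in $(S\cap N(k))\setminus N[u]$ that have no neighbour in
$Y\setminus N(k)$.

\claim{2}{For each $k\in K'$ there is a set $P$, with $u,k\in P$ and $|P|\le 5$, such that no mixed $P$-cell meets
$S\setminus S_k$. In particular, $S\setminus S_k$ is $5$-small.}
If $Y\setminus N(k)=\emptyset$, take $P=P(u)\cup\{k\}$, with notation as in \ref{partition}. Otherwise, apply
\ref{nested} to the vertex $k$, the stable set $S\cap N(k)$ and the clique $Y\setminus N(k)$. It gives
$y\in Y\setminus N(k)$ adjacent to every vertex of $S\cap N(k)$ that has a neighbour in $Y\setminus N(k)$. Then
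$$S\setminus S_k\subseteq (V(G)\setminus N(k))\cup N[u]\cup N(y),$$
and we take $P=P(u)\cup P(y)\cup\{k\}$. This proves (2).

\claim{3}{Let $k\in K'$, let $s\in S_k$, and let $t\in N(u)\setminus N(k)$ be adjacent to $s$. Let
$y\in Y\setminus N(k)$, and let $x\in K'$ be adjacent to $y$ and not to $t$. Then $x,s$ are adjacent if and only if $t,y$
are adjacent.}
The vertices $t,y$ belong to $N(u)$, and $k,x,s$ do not belong to $N[u]$. Since $s\in S_k$, it is nonadjacent to $y$, and
so $t\ne y$. Also $x\ne k$, since $y$ is adjacent to $x$ and not to $k$; and $s\ne k,x$. Thus $u,t,y,k,x,s$ are distinct.
If $xs$ is an edge and $ty$ is not, then $u,t,s,x,y$ are the vertices in order of a hole. If $ty$ is an edge and $xs$ is
not, then $k,s,t,y,x$ are the vertices in order of a hole. Both are impossible. This proves (3).

\bigskip

For $k\in K'$, let $J_k=(A\cap N(u))\setminus N(k)$.

\claim{4}{Let $k\in K'$, and let $M$ be the set of vertices in $D(Y\setminus N(k))$ that are not complete to $J_k$. Then
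$M$ is $1$-small.}
We may assume that $M\ne\emptyset$. Choose $J\subseteq J_k$ minimal such that no vertex of $M$ is complete to $J$. By
minimality, the sets $N(t)\cap K'\;(t\in J)$ are pairwise incomparable under inclusion; and since $J\subseteq N(u)$,
\ref{nested} implies that $J$ is a clique.

Next, apply \ref{nested} to the vertex $k$, the stable set $S_k$ and the clique $J$. It gives $t^*\in J$ such that every
neighbour of $t^*$ in $S_k$ is complete to $J$. Since $t^*\in A$, (2) implies that $S\setminus (S_k\cap N(t^*))$ is
$7$-small. So there exists $s^*\in S_k\cap N(t^*)$, and $s^*$ is complete to $J$.

Let $x\in M$. Choose $t\in J$ nonadjacent to $x$, and $y\in Y\setminus N(k)$ adjacent to $x$. The set
$S\setminus(S_k\cap N(t)\cap N(x))$ is $8$-small, so some $s\in S_k$ is adjacent to both $t,x$. By (3), $t$ is adjacent
to $y$. By (3) again, with $s^*$ in place of $s$, it follows that $x$ is adjacent to $s^*$. Thus $M\subseteq N(s^*)$.
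This proves (4).

\bigskip

Since $K'$ is not $19$-small, (1) with $X=Y$ and $r=17$ shows that there exists $j\in K'$ such that $D(Y\setminus N(j))$
is not $17$-small. Let
$$Y_0=Y\setminus N(j),\qquad Y_1=Y\cap N(j).$$
Every vertex of $K'$ has a common neighbour with $j$ in $Y$, and so $D(Y_1)=K'$. In particular, neither $D(Y_0)$ nor
$D(Y_1)$ is $6$-small.

We apply (1) to $Y_0$ and to $Y_1$ with $r=6$, and we apply (4) to $j$. This gives two $8$-small sets and one $1$-small
set. Their union is $17$-small, and so does not include $D(Y_0)$. Hence there exists $k\in D(Y_0)$ such that
\begin{itemize}
\item neither $D(Y_0\setminus N(k))$ nor $D(Y_1\setminus N(k))$ is $6$-small; and
\item $k$ is complete to $J_j$.
\end{itemize}
Let $T=N(u)\setminus (N[j]\cup N[k])$. A vertex of $T\cap A$ would belong to $J_j$ and be nonadjacent to $k$; so
$T\subseteq Z$.

\claim{5}{No vertex in $S_k\cap N(j)$ has a neighbour in $T$.}
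Suppose that $s\in S_k\cap N(j)$ is adjacent to $t\in T$. Let $x\in D(Y_1\setminus N(k))$ be nonadjacent to $t$, and let
$y\in Y_1\setminus N(k)$ be adjacent to $x$. Now $j$ is adjacent to $y$ and to $s$, and not to $t$. So (3), with $j$ in
place of $x$, shows that $t$ is adjacent to $y$. Then (3), applied to $x$ itself, shows that $x$ is adjacent to $s$. We
have shown that
$$D(Y_1\setminus N(k))\subseteq N(t)\cup N(s).$$
Since $t\in Z$ and $s\in S$, the set on the right is $3$-small, contrary to the choice of $k$. This proves (5).

\bigskip

Let $P$ be as in (2), and let $P'=P\cup\{j\}$. Then $|P'|\le 6$ and $u,j,k\in P'$. The set of vertices with a neighbour in
$T$ is $F(u,j,k)$, which is a union of $P'$-cells. Every mixed $P'$-cell contains a vertex of $S$. This vertex belongs to
$S_k\cap N(j)$, and so, by (5), it does not belong to $F(u,j,k)$. Consequently every mixed $P'$-cell is disjoint from
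$F(u,j,k)$, and so $F(u,j,k)$ is $6$-small.

But $Y_0\setminus N(k)\subseteq T$, and therefore $D(Y_0\setminus N(k))\subseteq F(u,j,k)$. This contradicts the choice of
$k$, and proves \ref{avoid}.~\bbox

\section{Signatures}\label{sec:signatures}

Let $(K,S)$ be a hard CS-pair in a $C_5$-free graph, with partition $(A,Z)$. A {\em signature} of $(K,S)$ is a sequence
$(u_1,u_2,a,a_1,a_1',a_2,a_2')$ of vertices, not necessarily distinct, such that
\begin{itemize}
\item $u_1,u_2\in Z$, and $|K\cap (N(u_1)\cup N(u_2))|$ is maximum over all choices of $u_1,u_2\in Z$;
\item $a\in K\setminus (N[u_1]\cup N[u_2])$; and
\item for $i=1,2$, we have $a_i,a_i'\in K\setminus N[u_i]$, and no vertex of $Z\cap N(u_i)$ is adjacent to both
$a_i,a_i'$.
\end{itemize}
Every hard pair has a signature. To see this, note that $Z$ is nonempty since it includes $S$; the vertex $a$ exists
since $N[u_1]\cup N[u_2]$ is $4$-small; and the last four vertices exist by \ref{avoid}.

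\begin{thm}\label{compare}
Let $(K,S)$ and $(K_0,S_0)$ be hard CS-pairs in a $C_5$-free graph $G$ that have a common signature, and let $(A_0,Z_0)$
be the partition of $(K_0,S_0)$. Then there exists $P\subseteq V(G)$ with $|P|\le 3$ such that no $P$-cell meets both
$K\cap Z_0$ and $S\cap Z_0$.
\end{thm}
\Proof
Let $(A,Z)$ be the partition of $(K,S)$, and let $(u_1,u_2,a,a_1,a_1',a_2,a_2')$ be the common signature. In this proof,
the word ``mixed'' and the sets $P(v)$ refer to $(K,S)$.

\claim{1}{$|K_0\cap A|>|K_0\cap (N(u_1)\cup N(u_2))|$.}
Let $i\in\{1,2\}$, and let $v\in K_0\cap N(u_i)$. Since $a_i,a_i'\in K_0\setminus N[u_i]$, the vertex $v$ is different from
both, and hence adjacent to both. Because the sequence is a signature of $(K,S)$, it follows that $v\notin Z$. Thus
$K_0\cap A$ includes $K_0\cap (N(u_1)\cup N(u_2))$. It also contains $a$, since $a\in K\cap K_0$; and $a$ is adjacent to
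neither of $u_1,u_2$. This proves (1).

\bigskip

Suppose that there is no set $P$ as in the theorem. Then $K\cap Z_0\ne \emptyset$; choose $b\in K\cap Z_0$. Since
$K_0\subseteq A_0$, we have $b\notin K_0$. Let
$$T=S\cap Z_0\cap N(b),\qquad Q=(K_0\cap A)\setminus N(b).$$

\claim{2}{Every vertex in $Q$ has a neighbour in $T$.}
Let $v\in Q$, and let $P=P(v)\cup\{b\}$. Since $|P|\le 3$, some $P$-cell $C$ meets both $K\cap Z_0$ and $S\cap Z_0$. In
particular $C$ is mixed. Since $v\in A$ and $b\in K$, \ref{partition} implies that $C\subseteq N(v)\cap N(b)$. So every
vertex of $C\cap S\cap Z_0$ is a neighbour of $v$ in $T$. This proves (2).

\bigskip

If $Q\ne\emptyset$, then by (2) and \ref{nested}, some $b'\in T$ is complete to $Q$. If $Q=\emptyset$, let $b'=b$. In
either case $b,b'\in Z_0$, and $K_0\cap A\subseteq N(b)\cup N(b')$. By (1),
$$|K_0\cap (N(b)\cup N(b'))|>|K_0\cap (N(u_1)\cup N(u_2))|.$$
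This contradicts the first condition in the definition of a signature of $(K_0,S_0)$, and so proves
\ref{compare}.~\bbox

We can now deduce \ref{main}. Here it is again:

\begin{thm}\label{main2}
There is a constant $c$ such that every non-null $C_5$-free graph $G$ has a CS-separator of size at most $c|G|^{21}$.
\end{thm}
\Proof
Let $n=|G|$. For $r\ge 0$, let $\mathcal{U}_r$ be the family of all sets $X$ such that, for some $P\subseteq V(G)$ with
$|P|\le r$, $X$ is a union of $P$-cells (possibly the empty union). There are at most $(n+1)^r$ choices of $P$, and the
number of $P$-cells is bounded in terms of $r$. Hence $|\mathcal{U}_r|=O(n^r)$ for each fixed $r$. Every CS-pair that is
not hard is separated by a member of $\mathcal{U}_{21}$.

For each hard pair $(K,S)$, choose a signature of $(K,S)$ in $G$, and a signature of $(S,K)$ in $\overline{G}$. Call the
resulting sequence of fourteen vertices the {\em record} of $(K,S)$. For each record that occurs, select one hard pair
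with that record. Let $\mathcal{F}$ be the family of all sets
$$(X\cap Z_0)\cup (X'\cap A_0),$$
where $(A_0,Z_0)$ is the partition of a selected pair and $X,X'\in\mathcal{U}_3$. Then
$$|\mathcal{F}|\le n^{14}|\mathcal{U}_3|^2=O(n^{20}).$$

Let $(K,S)$ be hard, let $(K_0,S_0)$ be the selected pair with the same record, and let $(A_0,Z_0)$ be its partition.
Take $P$ as in \ref{compare}, and let $X$ be the union of the $P$-cells that meet $K\cap Z_0$. Then $X\in\mathcal{U}_3$,
and $X$ separates $K\cap Z_0$ from $S\cap Z_0$.

In $\overline{G}$, the pairs $(S,K)$ and $(S_0,K_0)$ have a common signature, and the partition of $(S_0,K_0)$ is
$(Z_0,A_0)$. So \ref{compare}, applied in $\overline{G}$, gives $P'$ with $|P'|\le 3$ such that no $P'$-cell meets both
$S\cap A_0$ and $K\cap A_0$. Since $G$ and $\overline{G}$ have the same $P'$-cells, some $X'\in\mathcal{U}_3$ separates
$K\cap A_0$ from $S\cap A_0$.

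It follows that $(X\cap Z_0)\cup (X'\cap A_0)\in\mathcal{F}$ separates $K$ from $S$. Hence
$\mathcal{U}_{21}\cup\mathcal{F}$ is a CS-separator of size $O(n^{21})$, where the implied constant is absolute. This
proves \ref{main2}.~\bbox

\section{Remarks}

We close with some consequences and some questions. First, in the language of communication complexity, \ref{main} says
the following. If one player holds a clique and the other holds a stable set of an $n$-vertex $C_5$-free graph, then
their disjointness has a certificate of $21\log_2 n+O(1)$ bits that the two players can check separately. In general
graphs, $\Omega(\log^2 n)$ bits can be necessary~\cite{pabbaraju}.

Second, Yannakakis came to \ref{question} from the problem of whether the stable set polytope of a perfect graph is the
projection of a polytope with polynomially many facets. A polynomial CS-separator is necessary for this, but is not known
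to be sufficient, and we do not settle that problem. We do remove one possible obstruction. The stable set polytope of a
perfect graph is defined by the nonnegativity and clique constraints~\cite{chvatal}, and the slack of a stable set $S$ in
the constraint for a clique $K$ is $1-|K\cap S|$. Each member of a CS-separator gives a rectangle of positive entries of
the slack matrix, and each nonnegativity constraint needs one more rectangle. So:

\begin{thm}\label{rectangles}
For every $n$-vertex perfect graph, the positive entries of the slack matrix of its stable set polytope can be covered by
$O(n^{21})$ rectangles of positive entries.
\end{thm}
Thus arguments based on covering by rectangles cannot give a superpolynomial lower bound for these polytopes.

Third, we have made no attempt to optimize the exponent $21$. Also, the proof selects a hard pair for each record without
saying how to find one. Can a CS-separator of a $C_5$-free graph be constructed in polynomial time?

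Finally, it is natural to ask for the analogue of the Erd\H{o}s-Hajnal conjecture:

\begin{thm}\label{allH}
{\bf Question: }Is it true that for every graph $H$, the class of $H$-free graphs has the clique-stable set separation
property?
\end{thm}
Our method does not answer this. Already the construction of the partition in \ref{partition} depends on \ref{nested},
which is special to $C_5$.

\end{document}
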